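\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm-}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand\pa{\partial}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\T{\mathbb{T}}
\newcommand\bD{\mathbb{D}}
\newcommand\bA{\mathbf{A}}
\newcommand\bB{\mathbf{B}}
\newcommand\bW{\mathbf{W}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cU{\mathcal{U}}
\newcommand\fc{\mathfrak{c}}
\newcommand\ad{\operatorname{ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\pair[1]{\langle #1\rangle}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\wt[1]{\widetilde{#1}}

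\begin{document}
\title{An existence theorem for monopoles on three-manifolds with arbitrary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C07; Secondary 58J20, 31C12}
\keywords{Bogomolny equation, monopole, non-parabolic manifold, Callias operator, degree theory}

\begin{abstract}
We prove that an oriented Riemannian three-manifold of finite topological type carries an irreducible $SU(2)$ monopole of finite energy if and only if it is non-parabolic. Nothing is assumed about completeness, curvature, the asymptotic form of the metric, or the Betti numbers. On a non-parabolic manifold every sufficiently large mass occurs. If in addition every closed oriented surface separates, then there are non-flat monopoles of every mass, with the Higgs field vanishing at any prescribed point. The proof replaces the ends by a compact model and computes a degree which does not depend on their geometry. An example shows that the criterion fails for manifolds with infinitely many ends.
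\end{abstract}

\maketitle

\section{Introduction}
In \cite{callias}, C.\ Callias computed the index of a Dirac operator on Euclidean space coupled to a Higgs potential. A basic operator of this kind is the linearization of the Bogomolny equation
\[
	F_A = \ast\nabla_A\Phi ,
\]
where $A$ is a connection on an $SU(2)$ bundle $E$ over an oriented Riemannian three-manifold $X$, and $\Phi$ is a section of $\ad E$. Solutions are called {\em monopoles}. The {\em energy} of a monopole is $\cE=\int_X\abs{\nabla_A\Phi}^2$, and its {\em mass} is $\sup\abs\Phi$. On $\R^3$, C.\ Taubes constructed monopoles of every charge $k$ \cite{jaffe-taubes}, and the index of the linearization is $4k$.

The linear theory was later freed from Euclidean geometry. N.\ Anghel \cite{anghel} extended Callias' theorem to arbitrary complete manifolds of odd dimension. C.\ Kottke \cite{kottke-index} extended it to pseudodifferential families on asymptotically conic manifolds, with a view to the monopole moduli spaces of such manifolds, whose virtual dimension he computed in \cite{kottke-dim}. The nonlinear theory has remained tied to model geometries. Monopoles of finite energy have been constructed by A.\ Floer on asymptotically Euclidean manifolds \cite{floer}, by P.\ Braam on conformally compact manifolds \cite{braam}, and by G.\ Oliveira on asymptotically conic manifolds with $b_2=0$ when the mass is large \cite{oliveira}. In each case the linearized operator is inverted using the precise form of the metric at infinity.

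In this paper we determine exactly which three-manifolds of finite type carry monopoles. Recall that $X$ is {\em non-parabolic} if its Laplacian has a positive Green's function. Let $b(X)$ be the rank of the intersection pairing $H_1(X;\Q)\times H_2(X;\Q)\to\Q$. It is at most $b_2(X)$, and it vanishes exactly when every closed connected oriented surface separates $X$. The following is proved in section \ref{S:results}.

\begin{thm-}
Let $X$ be the interior of a compact connected oriented three-manifold, with any Riemannian metric. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is non-parabolic.
\item[(b)] $X$ carries a non-flat monopole of finite energy.
\item[(c)] For every integer $k\geq\max(b(X),1)$ and every sufficiently large $m$, $X$ carries an irreducible monopole of mass $m$ with $2\pi(k-1)m<\cE\leq 2\pi km$.
\end{enumerate}
If these hold and $b(X)=0$, then for every $m>0$ and every $p\in X$ there is a monopole of mass $m$ with $\Phi(p)=0$ and $0<\cE\leq2\pi m$.
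\end{thm-}

The idea is never to linearize the equation on $X$. We cut off the ends and close up what remains, so that monopoles become circle-invariant instantons on a closed four-manifold. We then count those whose Higgs field vanishes on $k$ prescribed loops and points. These zeros use up all of the available energy, so none can escape, however wild the metric is far away. The count is therefore independent of the mass. In the limit of infinite mass it reduces to the degree of a map between two tori, and this degree is not zero. The maximum principle then lets us exhaust $X$, and non-parabolicity keeps the limit from being trivial.

Three features of the result deserve comment.
\begin{itemize}
\item The metric is arbitrary. It may be incomplete, its curvature may be unbounded, and some of its ends may collapse. In this respect the theorem is a nonlinear counterpart of Anghel's.
\item The topology is arbitrary. Non-separating surfaces obstruct the usual gluing construction, and we overcome this by letting $b(X)$ of the zeros move along loops. The theorem therefore removes Oliveira's restrictions in the asymptotically conic case: $b_2=0$ is not needed for large mass, and large mass is not needed when $b_2=0$.
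\item The existence theorem really concerns a single end. It holds in infinite topological type as long as $b(X)$ is finite and one end is non-parabolic by itself. Non-parabolicity of $X$ alone is then not enough, as Proposition \ref{P:tree} shows.
\end{itemize}

Section \ref{S:background} collects what we need about monopoles, ends and invariant instantons. In section \ref{S:pinned} we define the count and show that it is independent of the mass. Section \ref{S:reduction} contains the main analytical work, which is the computation of the count at large mass. The existence theorems are proved in section \ref{S:results}, and compared with earlier work in section \ref{S:previous}.

\section{Monopoles and invariant instantons}\label{S:background}
We use the norm $\abs\xi^2=-\frac12\tr\xi^2$ on $\mathfrak{su}(2)$, and write $\Delta=-d^\ast d$ on functions. The letters $c$ and $C$ denote positive constants which may change from line to line.

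\subsection{Local theory}
By the Bianchi identity a monopole satisfies $\nabla^\ast\nabla\Phi=0$, so
\[
	\Delta\abs\Phi^2=2\abs{\nabla\Phi}^2 .
\]
Where $\Phi\neq0$ we put $\tau=\Phi/\abs\Phi$. Then $E=L\oplus L^{-1}$ with $\tau=\mathrm{diag}(i,-i)$, and $L$ inherits a connection by projection. A superscript $\perp$ denotes the component orthogonal to $\tau$. If $(A,\Phi)$ is a monopole for the metric $g$, then $(A,\Phi/m)$ is a monopole for $m^2g$, with energy $\cE/m$. Read in normal coordinates about a point $y$, this is the {\em rescaling at $y$}.

A pair $(A,\Phi)$ is a monopole if and only if $\bA=A+\Phi\,d\theta$ is an anti-self-dual connection, or {\em instanton}, on the product with a line or circle, suitably oriented. The linearized operator, with gauge fixing, is $D=d_\bA^\ast\oplus d_\bA^+$ acting on $\theta$-invariant one-forms. We use the following standard facts.
\begin{enumerate}
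\item[(M1)] A sequence of monopoles with locally bounded energy and locally bounded $\abs\Phi$, for smoothly converging metrics, has a subsequence which converges in $C^\infty_{\mathrm{loc}}$ modulo gauge. (The energy of $\bA$ in a four-dimensional ball of radius $r$ is $O(r)$, so Uhlenbeck's theorems apply \cite[\S4.4]{dk}.)
\item[(M2)] For a monopole of finite energy on $\R^3$, $\abs\Phi$ has a limit at infinity. If the limit is $1$, then $\cE\in2\pi\Z$ \cite[Ch.\ IV]{jaffe-taubes}. If moreover $\cE=2\pi$, the monopole is a translate of the Prasad-Sommerfield (BPS) solution, up to gauge \cite{donaldson-nahm}.
\item[(M3)] The BPS solution has $\abs\Phi=\coth 2r-1/2r$. At its only zero $\nabla\Phi$ is invertible, and elsewhere $(\nabla_e\Phi)^\perp\neq0$ for $e\neq 0$ orthogonal to the radial direction. On $r\geq1$ it differs from $(\bB^0+d\theta)\tau$ by $O(e^{-r})$ with all derivatives, where $\bB^0=B^0-d\theta/2r$ is the Dirac monopole of degree one. The $L^2(\R^3)$ kernel $H$ of $D$ is four-dimensional \cite{taubes-stability}. It is spanned by the three translation modes $\iota_vF_\bA$, $v\in\R^3$, and the phase mode $\nabla\Phi$.
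\end{enumerate}

\begin{lem}\label{L:blowup}
Let $(A_n,\Phi_n)$ be monopoles on geodesic balls of a fixed radius with uniformly bounded geometry. Suppose that $\abs{\Phi_n}\leq m_n\to\infty$ and
\[
	\int\abs{\nabla\Phi_n}^2+(m_n-\abs{\Phi_n})^2\leq Cm_n .
\]
Then a subsequence of the rescalings by $m_n$ at the centres converges to a monopole on $\R^3$. Either the limit is flat with $\abs\Phi\equiv1$, or its energy is at least $2\pi$, with equality only for a translate of the BPS solution.
\end{lem}
\begin{proof}
Convergence is (M1). By the Kato and Sobolev inequalities $\norm{m_n-\abs{\Phi_n}}_{L^6}\leq Cm_n^{1/2}$. After rescaling this gives $1-\abs\Phi\in L^6(\R^3)$ for the limit, so (M2) applies.
\end{proof}

\subsection{Ends}\label{S:ends}
Let $X$ be connected, and let $K\subset X$ be a compact domain. Consider the inequality
\begin{equation}\label{E:nonpar}
	\int_Ku^2\leq C\int_X\abs{\nabla u}^2
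\end{equation}
for locally Lipschitz functions $u$. The manifold $X$ is non-parabolic if and only if \eqref{E:nonpar} holds for all $u$ of compact support \cite{grigoryan}. We call an end $e$ of $X$ {\em non-parabolic} if \eqref{E:nonpar} holds for all $u$ which vanish on some neighbourhood of $e$. By the Poincar\'e inequality, neither condition depends on $K$.

If \eqref{E:nonpar} fails on one of these classes of functions, then a violating sequence, once normalized, converges locally in $H^1$ to a nonzero constant. Scaling and truncating, we obtain functions $\chi_n$ in the class with
\begin{equation}\label{E:cutoffs}
	0\leq\chi_n\leq1,\qquad \chi_n\to1\text{ in }L^2_{\mathrm{loc}},\qquad\int_X\abs{\nabla\chi_n}^2\to0 .
\end{equation}

\begin{lem}\label{L:ends}
A manifold with finitely many ends is non-parabolic if and only if one of its ends is.
\end{lem}
\begin{proof}
A function of compact support vanishes near every end, which gives one implication. If no end is non-parabolic, choose functions \eqref{E:cutoffs} for each end. Their minimum has compact support and again satisfies \eqref{E:cutoffs}.
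\end{proof}

\subsection{Invariant instantons}\label{S:instantons}
We recall the compactification of Atiyah \cite{atiyah} and Braam \cite{braam}, in the case we need. Let $Y$ be a closed connected oriented three-manifold with $b_1(Y)=b$. Let $\Omega$ be the complement in $Y$ of an open unknotted solid torus contained in a ball. Its boundary $\Sigma$ is a torus, and
\[
	b_1(\Omega)=b+1,\qquad b_2(\Omega)=b,\qquad H_1(\Omega,\Sigma;\Q)=H_1(Y;\Q).
\]
Give $\Omega$ a metric $g$ which equals $dt^2+g_\Sigma$ on a collar $0\leq t<2$, and let $\Omega_1$ be the complement of $\{t<1\}$.

Let $N=\pa(\Omega\times D^2)$. It is obtained from $\Omega\times S^1$ by collapsing the circles over $\Sigma$, and the circle acts on it with fixed set $\Sigma$. The sequence of the pair $(\Omega\times D^2,N)$ gives $b_1(N)=b+1$ and $b_2(N)\leq2b$. The classes pulled back from $H^2(\Omega;\R)$ form a $b$-dimensional subspace on which the intersection form vanishes. Hence the space $\cH^+$ of self-dual harmonic forms has dimension $b$, and
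\begin{equation}\label{E:projection}
	\text{pullback followed by projection is an isomorphism } H^2(\Omega;\R)\to\cH^+ .
\end{equation}

For $\ell\geq1$ choose functions $f_\ell$ on $\Omega$, depending smoothly on $\ell$, with $0<f_\ell\leq\ell$ in the interior, $f_\ell=t$ near $\Sigma$, and $f_\ell=\ell$ on $\Omega_1$. Then $g_\ell=g+f_\ell^2\,d\theta^2$ is a smooth invariant metric on $N$. Off $\Sigma$ it is conformal to $\hat g+\ell^2d\theta^2$, where
\[
	\hat g=(\ell/f_\ell)^2g .
\]
Note that $\hat g\geq g$, with equality on $\Omega_1$.

Consider equivariant $SU(2)$ bundles $E\to N$ on which the circle acts with weights $\pm w$ over $\Sigma$, where $w$ is a positive integer. Off $\Sigma$ an invariant connection has the form $\bA=A+\ell\Phi\,d\theta$, and it is an instanton exactly when $(A,\Phi)$ is a monopole for $\hat g$. The section $\ell\Phi$ is the difference between the covariant derivative along $\pa_\theta$ and the infinitesimal action. It is therefore smooth on $N$, and along $\Sigma$
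\[
	\abs\Phi=m:=w/\ell .
\]
The {\em charge} $k\in\Z$ is defined by $\int_\Sigma\pair{\Phi,F}=2\pi km$. The bundle is determined by $w$ and $k$. For an invariant instanton, the maximum principle and Stokes' theorem give
\begin{equation}\label{E:bounds}
	\abs\Phi\leq m,\qquad\cE=\int_\Omega\abs{\nabla\Phi}^2_{\hat g}\,d\mathrm{vol}_{\hat g}=2\pi km,\qquad\norm{F_\bA}^2_{L^2(N)}=8\pi^2kw .
\end{equation}
If $k\geq1$ it is irreducible, in the sense that its stabilizer in the invariant gauge group is $\pm1$. Indeed, otherwise $\Phi$ would be a parallel unit section times a harmonic function with constant boundary values, and $\cE$ would vanish.

\begin{lem}\label{L:uhlenbeck}
Let $\bA_n$ be invariant instantons of weight $w$ and charge $k$ for the metrics $g_{\ell_n}$, where $\ell_n\to\ell$. Modulo invariant gauge transformations, a subsequence converges smoothly off a finite subset of $\Sigma$ to an invariant instanton on $N$ of weight $w$ and charge $k'\leq k$. If $k'=k$, the convergence is smooth on $N$.
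\end{lem}
\begin{proof}
Apply Uhlenbeck's compactness theorem \cite[\S4.4]{dk}, as in \cite{braam}. The concentration set is finite and invariant, so it lies in $\Sigma$. The Higgs fields are bounded and satisfy $\ell_n\nabla\Phi_n=-\iota_{\pa_\theta}F_{\bA_n}$, so they converge off this set. The same equation extends their limit across the removable singularities. The limit defines a lift of the circle action, of weight $w$, which preserves the limiting connection, and averaging makes the gauge transformations equivariant. The assertions about $k'$ follow from \eqref{E:bounds}.
\end{proof}

\subsection{The index and the orientation}\label{S:index}
Since $\chi(\Omega)=0$, the field $\pa_t$ extends to a unit vector field on $\Omega$. (This is the reason for taking $\Sigma$ to be a torus.) Sending it to $f_\ell^{-1}\pa_\theta$, and rotating its orthogonal complement, defines an invariant almost complex structure $J$ on $N$, compatible with $g_\ell$ and the orientation. As in \cite{donaldson-orient}, $J$ gives complex structures on $\Lambda^1$ and $\Lambda^0\oplus\Lambda^+$ for which the symbol of $D$ is complex linear. So there is a bundle map $\Theta$, acting only on forms and independent of $\bA$, such that $D+\Theta$ is complex linear. The path $D+\sigma\Theta$, $0\leq\sigma\leq1$, orients the determinant line of $D$ on invariant forms. This orientation is gauge invariant and continuous in $\bA$ and $\ell$.

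\begin{lem}\label{L:index}
On invariant forms, $D$ has real index $4k$.
\end{lem}
\begin{proof}
The fixed torus $\Sigma$ has trivial tangent and normal bundles, and over it $\ad E\otimes\mathbb C=1\oplus L^2\oplus L^{-2}$ with $\deg L=\pm k$. By the equivariant index theorem \cite{atiyah-singer}, the character of the index of $D+\Theta$ is
\[
	\pm2k\,(q^{2w}-q^{-2w})/(1-q^{\pm1}),\qquad q\in S^1 .
\]
This is a sum of $4w$ consecutive powers of $q$, including $q^0$, all with the same coefficient $\pm2k$. The full real index is $8c_2(E)=16kw$, so the coefficient is $2k$.
\end{proof}

This agrees with Braam's dimension formula, and with the index of the Callias operator on $\R^3$. The corresponding operator $D_0=d^\ast\oplus d^+$ on invariant real forms has index $b_1(N)-1-b=0$.

\section{Pinned monopoles}\label{S:pinned}
Fix $k\geq\max(b,1)$. Choose disjoint embedded loops $\gamma_1,\ldots,\gamma_b$ in the interior of $\Omega_1$ which form a basis of $H_1(Y;\Q)$. For $b<i\leq k$ let $\gamma_i=\{p_i\}$ be further distinct points. The product $\T=\gamma_1\times\cdots\times\gamma_k$ is a $b$-dimensional torus.

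Choose orthonormal vector fields $\nu_i,e_i$ along $\gamma_i$ and normal to it. The {\em spoke} at a point of $\gamma_i$ is the geodesic of a small fixed length in the direction $\nu_i$. We extend $e_i$ along it by parallel transport. The outer ends of the spokes trace out a parallel copy $\gamma_i'$ of $\gamma_i$. Join the $\gamma_i'$ by arcs, creating no new cycles and avoiding the $\gamma_j$, to form a connected graph $\Gamma$. Let $K_0\subset\Omega_1$ be a compact domain whose interior contains $\Gamma$ and all the spokes. Finally, choose a loop $\gamma_0'\subset\Sigma$ such that $\gamma'_0,\ldots,\gamma'_b$ is a basis of $H_1(\Omega;\Q)$.

Let $\bA$ be an irreducible invariant connection of weight $w$ and charge $k$, and let $x=(x_i)\in\T$. Let $y_i$ be the point at distance $1/m$ from $x_i$ along its spoke. We call $(\bA,x)$ {\em pinned} if the following hold.
\begin{enumerate}
\item[(P1)] $\Phi(x_i)=0$ for every $i$.
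\item[(P2)] $\Phi$ has no zero on $\Gamma$ or on the spokes from the $y_i$ outward, and $v_i=(\nabla_{e_i}\Phi)^\perp(y_i)\neq0$.
\item[(P3)] The connection on $L$ has trivial holonomy around $\gamma_0',\ldots,\gamma_b'$.
\item[(P4)] The vectors $v_i/\abs{v_i}$ all agree after parallel transport in the plane bundle $\tau^\perp\cong L^2$, out along the spokes and then along $\Gamma$ to a base point.
\end{enumerate}
By (P3), the transport along $\Gamma$ does not depend on the path. When $k=1$ and $b=0$ we omit (P2) and (P4). The remaining conditions then make sense for every $m$, because $L$ is always defined along $\Sigma$.

Let $\cU_\ell$ be the space of pinned pairs modulo invariant gauge transformations, in a Sobolev completion of high order. Condition (P2) is open. The other conditions amount to $3k+(b+1)+(k-1)=4k+b$ equations with values in oriented spaces. They are cut out transversally, since they can be varied independently by changing $\Phi$ near the $x_i$, and $A$ along the loops and the spokes. Thus $\cU_\ell$ is a Hilbert manifold, and by section \ref{S:index} the self-dual curvature $F^+$ is an oriented Fredholm section over it, of index
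\[
	4k+\dim\T-(4k+b)=0 .
\]
If its zero set is compact, it has a degree $\deg(w,\ell)\in\Z$, the signed count of the zeros of a generic perturbation. This is invariant under homotopies whose total zero set is compact \cite{elworthy-tromba}.

Compactness will depend on the geometry outside $K_0$ only through a constant $C_0$ such that
\begin{equation}\label{E:poincare}
	\int_{K_0}u^2\leq C_0\int_\Omega\abs{\nabla u}_g^2\quad\text{for all Lipschitz $u$ with $u|_\Sigma=0$.}
\end{equation}
In dimension three, enlarging the metric conformally increases the Dirichlet integral. So \eqref{E:poincare} also holds with $\hat g$ in place of $g$.

\begin{prop}\label{P:concentration}
Fix the Riemannian domain $K_0$, the loops, points and spokes in it, and $C_0$. Consider a sequence of manifolds $\Omega\supset K_0$ satisfying \eqref{E:poincare}, and of invariant instantons over them, of charges $k'\leq k$ and masses $m\to\infty$, which satisfy {\rm(P1)} for some $x\in\T$. Then eventually $k'=k$, and the rescalings at each $x_i$ converge to the BPS solution. At points of a compact subset of the interior of $K_0$ whose distance to $\{x_i\}$ is much larger than $1/m$, the rescalings converge to the flat solution with $\abs\Phi\equiv1$.

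Consequently there is $m_0$, depending only on the fixed data, such that every such instanton with $m\geq m_0$ has charge $k$, satisfies {\rm(P2)}, has energy at least $2\pi(k-\frac12)m$ in $K_0$, and satisfies $\abs{\nabla_v\Phi(x_i)}\geq cm^2\abs v$ for all $v$.
\end{prop}
\begin{proof}
The function $u=m-\abs\Phi$ vanishes on $\Sigma$. By \eqref{E:bounds} and \eqref{E:poincare}, $\int_{K_0}u^2\leq2\pi kC_0m$, so Lemma \ref{L:blowup} applies. The limit at $x_i$ has a zero at the origin, and hence has energy at least $2\pi$. The $\gamma_i$ are disjoint and the total rescaled energy is $2\pi k'$. So $k'=k$, each of these limits is the BPS solution centred at the origin, and no energy is left for any other limit. The last assertions follow from (M3) by contradiction.
\end{proof}

\begin{cor}\label{C:invariance}
Fix $\Omega$ and $w$. Then $\deg(w,\ell)$ is defined and independent of $\ell$ in the range $w/\ell\geq m_0$. If $k=1$ and $b=0$, it is defined and independent of $\ell$ for all $\ell\geq1$.
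\end{cor}
\begin{proof}
Take a sequence of pinned instantons with $\ell$ in a compact part of the range, and apply Lemma \ref{L:uhlenbeck}. The convergence is smooth near $K_0$, so the limit satisfies (P1). If $m\geq m_0$, Proposition \ref{P:concentration} shows that the limit has charge $k$ and satisfies (P2). If $k=1$, the limit has charge one for every $m$, since in charge zero $\abs\Phi\equiv m$ by \eqref{E:bounds}. In both cases the convergence is smooth on $N$, so (P3) and (P4) pass to the limit. The total zero set is therefore compact.
\end{proof}

\section{Reduction to Dirac monopoles}\label{S:reduction}
In this section $\Omega$ and its metric are fixed, $\ell=1$, and $m=w$ tends to infinity. Our goal is the following.

\begin{prop}\label{P:degree}
For all sufficiently large $w$, $\deg(w,1)\neq0$.
\end{prop}

We first describe a compact $b$-dimensional space $\cD$ of abelian fields, with an obstruction map $\omega:\cD\to\cH^+$ of nonzero degree. We then show that the pinned instantons are the zeros of a small perturbation of $\omega$, and that the orientations agree up to one overall sign. Throughout, $r$ is the distance in $N$ to the circles $\{x_i\}\times S^1$, and all forms and gauge transformations are invariant. Connections on line bundles are written as real one-forms.

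\subsection{Dirac configurations}
Fix a Green's function on a neighbourhood of the $\gamma_i$. Let $G_i$ be its multiple with $-\Delta G_i=2\pi\delta_{x_i}$, and let $B_i$ be a connection near $x_i$ with curvature $-{\ast}dG_i$. Then $B_i-G_i\,d\theta$ is a singular abelian instanton, which we call the {\em local model}.

A {\em Dirac configuration} $z=(x,L,\bB)$ consists of a point $x\in\T$, a Hermitian line bundle $L$ over $\Omega\setminus\{x_i\}$, and an invariant connection $\bB$ on its pullback to $N\setminus\{r=0\}$. We require that $\bB$ differ from the local model by a smooth form near each circle, that it have trivial holonomy around $\gamma_0',\ldots,\gamma_b'$, and that
\[
	\omega(z):=F_\bB^+\ \text{ belong to }\cH^+ .
\]
Let $\cD_\infty$ be the set of isomorphism classes of Dirac configurations, and let $\cD=\{\abs\omega\leq1\}\subset\cD_\infty$.

\begin{lem}\label{L:dirac}
$\cD_\infty$ is a covering space of $\T$, and $\omega:\cD_\infty\to\cH^+$ is proper and has nonzero degree.
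\end{lem}
\begin{proof}
Fix $x$, and a bundle $L$ with the degree of the local model about each $x_i$. By Hodge theory on $N$ there is a connection with the required singularities and with $F^+\in\cH^+$. It is unique up to gauge and flat twisting. The map $\mathrm{Hom}(H_1(\Omega),U(1))\to U(1)^{b+1}$ given by the loops $\gamma_j'$ is onto, with kernel of some finite order $n_0$. So each topological type of $L$, modulo torsion, gives exactly $n_0$ configurations.

The zero set of a generic section of $L$ is a one-chain $Z$ whose boundary, modulo $\Sigma$, is $\pm\sum x_i$. By Stokes' theorem,
\[
	\pair{\omega(z),\omega'}_{L^2}=\pm2\pi\int_{Z\times S^1}\omega',\qquad\omega'\in\cH^+ .
\]
Changing $L$ changes $Z$ by a class in $H_1(\Omega,\Sigma;\Z)\cong H^2(\Omega;\Z)$. By \eqref{E:projection}, these classes map onto a lattice $\mathbb L\subset\cH^+$, with only torsion in the kernel. Hence $\omega$ descends to a smooth map of $b$-dimensional tori
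\[
	P:\T\to\cH^+/\mathbb L ,
\]
and $\cD_\infty$ is an $n_0$-sheeted cover of the fibre product of $P$ with $\cH^+\to\cH^+/\mathbb L$. Moving $x_i$ once around $\gamma_i$ adds $\pm\gamma_i$ to $Z$. Since the $\gamma_i$ form a basis of $H_1(\Omega,\Sigma;\Q)$, the map $P$ is an isomorphism on rational $H_1$. Thus $\deg\omega=n_0\deg P\neq0$. (If $b=0$, then $\cD_\infty$ consists of $n_0$ points.)
\end{proof}

\subsection{Approximate solutions}
Let $z\in\cD$. Use normal coordinates at $x_i$ adapted to $\nu_i,e_i$. There $G_i-1/2r$ and $dG_i-d(1/2r)$ are bounded, and each further derivative costs a factor $1/r$. So in radial gauge
\[
	\abs{\nabla^j(\bB-\bB^0)}\leq C_jr^{-j},
\]
uniformly on the compact set $\cD$. The radial identification of $L$ with the Dirac bundle is unique up to a phase, the {\em gluing parameter} at $x_i$.

Let $\bA_0$ be the BPS solution of mass $m$ on $r\leq m^{-1/2}$, and the connection $(\bB+m\,d\theta)\tau$ on $r\geq2m^{-1/2}$. Interpolate with a cutoff function in between, using (M3). The result has weight $w$ and charge $k$, and satisfies (P1), (P2) and (P3). Changing the $i$th gluing parameter rotates $v_i$, so we can arrange (P4) as well. This determines $\bA_0=\bA_0(z)$ up to gauge. Let $\Phi_0$ be its Higgs field.

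Put $\rho=\max(r,1/m)$ and $\delta=3/4$, and fix $0<\alpha<1$. For $j=0,1,2$ define
\[
	\norm s_j=\sup_N\,(m\rho)^\delta\rho^{2-j}\Big(\sum_{i\leq j}\rho^i\abs{\nabla^is}+\rho^{j+\alpha}[\nabla^js]_\alpha\Big).
\]
Here $\nabla$ is coupled to $\bA_0$, and the H\"older seminorm is taken on balls in $N$ of radius $c\rho$. We use $\norm\cdot_2$ for infinitesimal gauge transformations, $\norm\cdot_1$ for one-forms, and $\norm\cdot_0$ for sections of $\Lambda^0\oplus\Lambda^+$. We have $\abs{\nabla^jF_{\bA_0}}\leq C_j\rho^{-2-j}$, so the Schauder estimates hold in these norms with constants independent of $m$ and $z$. Also $\norm{[a\wedge a']}_0\leq C\norm a_1\norm{a'}_1$.

The form $F^+_{\bA_0}-\omega(z)\Phi_0/m$ is $O(1)$ on $r\leq m^{-1/2}$, is $O(m^{1/2})$ on the interpolation region, and is $O(1/mr)$ outside. Hence
\begin{equation}\label{E:error}
	\norm{F^+_{\bA_0}-\omega(z)\Phi_0/m}_0\leq Cm^{-1/8}.
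\end{equation}

For fixed $x$ and small $\norm a_1$, we write the pinning conditions on $\bA_0+a$ as $\fc(a)=0$. The components of $\fc(a)\in\R^{4k+b}$ are the values $\Phi(x_i)/m$, the holonomy angles in (P3) multiplied by $m^\delta$, and the angles in (P4), computed along fixed paths. From the $y_i$ outward $\abs{\Phi_0}\geq cm$. There $a$ changes $\tau$ by $O((m\rho)^{-1-\delta})\norm a_1$, and changes the connection on $L$ by $O((m\rho)^{-\delta}\rho^{-1})\norm a_1$, analytically in $a$. The integral of this weight is $O(1)$ along a spoke, and $O(m^{-\delta})$ along $\Gamma$ or $\gamma_0'$. So the first two derivatives of $\fc$ are uniformly bounded on a ball of fixed radius.

We shall also use the functional
\[
	\lambda(a)=\pair{d_{\bA_0}^\ast a,\Phi_0}_{L^2}=\pair{a,d_{\bA_0}\Phi_0}_{L^2}.
\]
It is uniformly bounded with respect to $\norm\cdot_1$, because $\abs{d_{\bA_0}\Phi_0}\leq C\rho^{-2}$. In both $\lambda$ and the angles of (P4), the region $\rho\geq R/m$ contributes only $O(R^{-\delta})\norm a_1$.

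\subsection{The linear problem}
Let $U$ be a finite-dimensional complex space of smooth invariant sections of $\Lambda^0\oplus\Lambda^+$. We take it to contain $\R\oplus\cH^+$, and to be so large that it spans the cokernel of $D_0+\sigma\Theta$ for all $\sigma\in[0,1]$. For $u\in U$ put $\iota u=m^{-\delta}u\,\Phi_0/m$, so that $\norm{\iota u}_0\leq C\abs u$. In this subsection $D$ and $d$ are coupled to $\bA_0$.

\begin{lem}\label{L:limits}
Let $m\to\infty$ along a sequence, with $z$ varying in $\cD$, and with $\sigma_n\to\sigma$ and $u_n\to u$. Suppose that $\norm{a_n}_1$ is bounded and that $\norm{(D+\sigma_n\Theta)a_n-\iota u_n}_0\to0$. Then, after passing to a subsequence:
\begin{enumerate}
\item $m^\delta\pair{a_n,\tau}$ converges off the circles to a smooth form $a^\infty$ on $N$ with $(D_0+\sigma\Theta)a^\infty=u$;
\item the rescalings of $a_n$ at $x_i$ converge to an element $a^i\in H$;
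\item if all these limits vanish, then $\norm{a_n}_1\to0$.
\end{enumerate}
The same holds for $D_0$ on real forms, and for $d^\ast d$ on sections of $\ad E$ with the norm $\norm\cdot_2$. In these two cases the limits at the $x_i$ are always zero.
\end{lem}
\begin{proof}
The H\"older bounds give local $C^1$ convergence of subsequences. The limit in (1) is $O(r^{-7/4})$ and solves the equation off a set of codimension three. Since $7/4<2$, it is a weak solution on $N$, and hence smooth. The terms $\Theta$ and $\iota u_n$ disappear under rescaling. So the limit in (2) solves $Da^i=0$ for the BPS solution. It is $O(r^{-7/4})$, and so lies in $L^2(\R^3)$.

Suppose that the limits vanish but $\norm{a_n}_1\geq c$. Then $u=0$, and by the Schauder estimate there are points at which $(m\rho)^\delta\rho\abs{a_n}\geq c$. By (2), $m\rho\to\infty$ at these points. Invariance gives $\abs{[\Phi_0,a_n]}\leq C(\abs{\nabla a_n}+\abs{a_n})$, so
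\[
	(m\rho)^\delta\rho\abs{a_n^\perp}\leq C(m\rho)^{-1}\to0 .
\]
Therefore the lower bound holds for $\pair{a_n,\tau}$, and (1) forces $\rho\to0$. Now dilate so that the points lie at unit distance from the nearest circle, and normalize. In the limit we obtain a nonzero $\theta$-invariant real one-form on $(\R^3\setminus0)\times\R$, annihilated by $D_0$ and bounded by $Cr^{-7/4}$. Its components are harmonic on $\R^3\setminus0$. Since $7/4$ is not an integer, expansion in spherical harmonics shows that they vanish, a contradiction.

For real forms the limits at the $x_i$ are decaying harmonic forms on $\R^3$, and so vanish. For $d^\ast d$ the bound is $r^{-3/4}$. The singularities are removable because $3/4<1$, and the intermediate limit vanishes because $3/4$ is not an integer. The limits at the $x_i$ have subharmonic norm and decay, so they vanish too.
\end{proof}

Let $\bD'(a,\dot\omega)=(d^\ast a,\ d^+a-\dot\omega\,\Phi_0/m,\ d\fc(a))$, where $\dot\omega\in\cH^+$. By Lemma \ref{L:index} this has index zero, and if it is invertible then the orientation of section \ref{S:index} gives it a sign. Since $\Phi_0/m$ is nearly parallel, the inverse cannot be expected to be uniformly bounded. We therefore add one unknown $s\in\R$ and one equation:
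\[
	\bD(a,\dot\omega,s)=\big(d^\ast a-s\,\Phi_0/m,\ d^+a-\dot\omega\,\Phi_0/m,\ d\fc(a),\ \lambda(a)\big).
\]
We give $(\dot\omega,s)$ the norm $m^\delta(\abs{\dot\omega}+\abs s)$. Subtracting from the last component the $L^2$ pairing of the first with $\Phi_0$ leaves $s\norm{\Phi_0}_{L^2}^2/m$. So $\bD$ is invertible if and only if $\bD'$ is, and they have the same sign.

\begin{prop}\label{P:linear}
For large $m$ the operator $\bD$ is invertible, with inverse bounded independently of $m$ and $z\in\cD$. Its sign does not depend on $z$.
\end{prop}
\begin{proof}
If the bound fails, Lemma \ref{L:limits} gives limits $(a^\infty,a^1,\ldots,a^k)$, not all zero, which satisfy the limiting equations. Here $D_0a^\infty\in\R\oplus\cH^+$, which is the cokernel of $D_0$, so $a^\infty$ is harmonic. The holonomy conditions say that its periods around the $\gamma_j'$ vanish, so $a^\infty=0$. The conditions on $\Phi(x_i)$ exclude the translation modes, because $\nabla\Phi(0)$ is invertible. So $a^i=c_i\nabla\Phi$. This mode is the infinitesimal gauge transformation by $\Phi$, and it rotates the transport of $v_i$ to infinity at a fixed nonzero rate. So the angles of (P4) give $c_1=\cdots=c_k$. Finally $\lambda$ gives $\sum c_i=0$. Thus all the limits vanish, a contradiction. As the index is zero, $\bD$ is invertible.

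To compare signs, consider
\[
	\cK_\sigma=\{(a,u):(D_0+\sigma\Theta)a=u\in U\},\qquad
	\cK_\sigma(z)=\{(a,u):(D+\sigma\Theta)a=\iota u\}.
\]
The spaces $\cK_\sigma$ form a vector bundle of rank $\dim U$ over $[0,1]$ which does not involve $z$. Define
\[
	\pi_\sigma:\cK_\sigma(z)\to\cK_\sigma\oplus H^k
\]
by orthogonal projection of $(m^\delta\pair{a,\tau},u)$ over $\{r\geq c\}$, and of the rescalings of $a$ over a fixed ball. Take these sets so large that restriction to them is injective on every $\cK_\sigma$ and on $H$. By Lemma \ref{L:limits}, $\pi_\sigma$ and its inverse on its image are uniformly bounded for large $m$. By Lemma \ref{L:index}, $\dim\cK_\sigma(z)\geq4k+\dim U$. So $\pi_\sigma$ is an isomorphism, $\iota U$ spans the cokernel of $D+\sigma\Theta$, and the determinant line is $\det\cK_\sigma(z)\otimes\det U^\ast$.

At $\sigma=1$, the map $\pi_1$ is complex linear up to an error which tends to zero, if the $i$th copy of $H$ is given the complex structure $J(x_i)$. The compatible complex structures form a connected family, so they all orient $H$ in the same way. Hence $\pi_1$ carries the complex orientation to an orientation of $\cK_1\oplus H^k$ which is independent of $z$. By continuity in $\sigma$, the same is true of $\pi_0$ and the orientation of section \ref{S:index}.

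Up to a universal factor, the sign of $\bD$ is the sign of the finite-dimensional map
\[
	\cK_0(z)\to U/(\R\oplus\cH^+)\oplus\R^{4k+b+1},\qquad(a,u)\mapsto([u],d\fc(a),\lambda(a)).
\]
Its composition with $\pi_0^{-1}$ converges, uniformly in $z$, to the limiting system of the first paragraph. That system is invertible and does not depend on $z$.
\end{proof}

\begin{lem}\label{L:slice}
There are $\epsilon,C>0$ such that, for large $m$, every connection $\bA_0+a$ with $\norm a_1\leq\epsilon$ is gauge equivalent to some $\bA_0+a'$ with $d^\ast a'=0$ and $\norm{a'}_1\leq C\norm a_1$.
\end{lem}
\begin{proof}
Use gauge transformations $\exp\zeta$ with $\zeta=\xi+\kappa\,\Phi_0/m$, $\kappa\in\R$, and the norm $\norm\xi_2+\abs\kappa$. Multiplication by $\Phi_0/m$ is bounded in our norms, and $\norm{d(\Phi_0/m)}_1\leq C$. So $a'$ depends on $(\xi,\kappa)$ with uniformly bounded derivatives. Fix $q\in\Sigma$. We solve
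\[
	d^\ast a'=s\,\Phi_0/m,\qquad\lambda(a')=0,\qquad m^\delta\pair{\xi(q),\tau}=0
\]
for $(\xi,\kappa,s)$. The first two equations force $s=0$.

By the inverse function theorem, it suffices to bound the inverse of the linearization at $a=0$, which has index zero. Suppose that a sequence of unit vectors has image tending to zero. The Higgs field of the BPS solution is harmonic, so the limits of $\xi$ at the $x_i$ are harmonic and decaying, and vanish. The equation $\lambda(d\zeta)\to0$ then gives $\kappa\to0$. Now Lemma \ref{L:limits} applies to $\xi$. The limit $\xi^\infty$ has constant Laplacian on $N$ and vanishes at $q$. So $\xi^\infty=0$, $m^\delta s\to0$ and $\norm\xi_2\to0$, a contradiction.
\end{proof}

\subsection{Gluing and its converse}
Consider the system
\begin{equation}\label{E:thick}
	d_{\bA_0}^\ast a=0,\qquad F^+_{\bA_0+a}=\wt\omega\,\Phi/m,\qquad\fc(a)=0
\end{equation}
for $a$ and $\wt\omega\in\cH^+$, where $\Phi=\Phi_0+a(\pa_\theta)$. As before, we replace its first equation by the equivalent pair $d^\ast_{\bA_0}a=s\,\Phi_0/m$, $\lambda(a)=0$. At $(a,\wt\omega,s)=(0,\omega(z),0)$ the error is bounded by \eqref{E:error}, and the derivative is $\bD+O(1/m)$. The second derivative is uniformly bounded nearby.

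By Proposition \ref{P:linear} and the contraction mapping principle, there is $\epsilon>0$ with the following property. For large $m$ and all $z\in\cD$, the system \eqref{E:thick} has exactly one solution with
\begin{equation}\label{E:ball}
	\norm a_1+m^\delta\abs{\wt\omega-\omega(z)}\leq\epsilon .
\end{equation}
For this solution the left side of \eqref{E:ball} is $O(m^{-1/8})$. We write it as $(\bA(z),\wt\omega(z))$. The linearization there, with $x$ held fixed, differs from $\bD$ by $o(1)$. So it is invertible, with a sign independent of $z$.

\begin{prop}\label{P:converse}
For large $m$, every pinned instanton is gauge equivalent to $\bA(z)$ for some $z\in\cD$ with $\wt\omega(z)=0$.
\end{prop}
\begin{proof}
Take a sequence of pinned instantons $(\bA,x)$ with $m\to\infty$. It suffices to prove the claim along a subsequence.

{\em Step 1: $\bA$ is exponentially close to an abelian connection.} In this step we use the complete metric $\hat g$, which equals $t^{-2}(dt^2+g_\Sigma)$ near $\Sigma$. It has bounded geometry. By Hardy's inequality $\int u^2\leq C\int\abs{\nabla u}^2$ for $u=m-\abs\Phi$, so Lemma \ref{L:blowup} applies at arbitrary sequences of points. The proof of Proposition \ref{P:concentration} therefore holds throughout the interior of $\Omega$.

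Let $\varrho$ be a positive function, smooth off the $x_i$, which equals $r$ near the $x_i$ and $-\log t$ near $\Sigma$. Put $\Psi=\nabla\Phi$. Given $\eta>0$, there is $R_1\geq 1$ such that eventually
\[
	\abs\Phi\geq(1-\eta)m,\qquad\abs\Psi\leq\eta m^2,\qquad\abs{\nabla\Psi}\leq\eta m^3\qquad\text{on }\{\varrho\geq R_1/m\}.
\]
The equations $d_A\Psi=[\ast\Psi,\Phi]$ and $d_A^\ast\Psi=0$, with the Weitzenb\"ock formula, give
\[
	\nabla^\ast\nabla\Psi=[\Phi,[\Phi,\Psi]]-\mathrm{Ric}(\Psi)+O(\abs\Psi\abs{\Psi^\perp}).
\]
Let $\Xi=[\Phi,\Psi]$, so that $\abs\Xi=2\abs\Phi\abs{\Psi^\perp}$. Then $\nabla^\ast\nabla\Xi=[\Phi,\nabla^\ast\nabla\Psi]-2\sum_j[\Psi_j,\nabla_j\Psi]$. A bracket vanishes when both entries are parallel to $\tau$, and $2\abs\Phi\abs{(\nabla\Psi)^\perp}\leq\abs{\nabla\Xi}+C\abs\Psi\abs{\Psi^\perp}$. Hence
\[
	\nabla^\ast\nabla\Xi=-4\abs\Phi^2\,\Xi+O\big((\eta m^2+1)\abs\Xi+\eta m\abs{\nabla\Xi}\big).
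\]
For small $\eta$ this yields $\Delta\abs\Xi^2\geq m^2\abs\Xi^2$ on $\{\varrho\geq R_1/m\}$.

For small $c$ we have $\Delta e^{-cm\varrho}\leq m^2e^{-cm\varrho}$ on this set, and $\abs\Xi\to0$ at $\Sigma$. By the maximum principle $\abs\Xi\leq Cm^3e^{-cm\varrho}$. All derivatives of the rescalings are bounded, by (M1), so interpolation gives similar decay for the derivatives of $\Xi$.

Write $\bA=\bB'\tau+\bW$ on $\{\varrho\geq R_1/m\}$, where $\bB'$ is the connection on $L$. The form $\bW$ is a constant multiple of $[\tau,\nabla\tau]$. Passing from $\hat g$ to the metric of $N$ costs only powers of $m/t$, while $e^{-cm\varrho}=t^{cm}$ near $\Sigma$. So for $R\geq R_1$, on $\{r\geq R/m\}$,
\[
	\norm\bW_1+\norm{F^+_{\bB'}}_0\leq Ce^{-cR},
\]
where we have used $F^+_{\bB'}\tau=-(\bW\wedge\bW)^+$. Here the norms may be computed with $\bB'\tau$.

{\em Step 2: construction of $z$.} Fix a large $R$. We call a quantity {\em small} if it is at most $Ce^{-cR}+o(1)$ as $m\to\infty$. The rescalings at $x_i$ converge to the BPS solution. So by (M3), on the shell $R/m\leq r\leq2R/m$, the connection $\bB'-m\,d\theta$ differs in a suitable gauge from the local model by a form of small norm. Interpolate between the two on this shell, and use the local model inside it. This gives a connection $\bB''$ with the singularities of a Dirac configuration, for which $F^+_{\bB''}$ is smooth on $N$ and has small norm.

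By Hodge theory there are unique $\beta$ and $\omega\in\cH^+$ with
\[
	d^\ast\beta=0,\qquad d^+\beta=F^+_{\bB''}-\omega,\qquad\oint_{\gamma_j'}\beta=0\quad(0\leq j\leq b).
\]
Lemma \ref{L:limits} for real forms, used as in Proposition \ref{P:linear}, gives $\norm\beta_1+m^\delta\abs\omega\leq C\norm{F^+_{\bB''}}_0$. So both terms are small. By (P3), $\bB=\bB''-\beta$ defines a Dirac configuration $z\in\cD$ with $\omega(z)=\omega$.

{\em Step 3: comparison with $\bA_0(z)$.} Up to small errors, $\bA$ and $\bA_0(z)$ both agree with the BPS solution on $r\leq2R/m$, and with $(\bB+m\,d\theta)\tau$ on $r\geq R/m$. On each shell the two resulting identifications of the bundles differ by a gauge transformation which has small covariant derivative and nearly commutes with $\tau$. It is therefore a constant phase, up to a small error. Absorb the phase into the gluing parameter, and remove the error with a cutoff function. Since $\bA$ satisfies (P4), the gluing parameters so obtained satisfy (P4) up to a small error. Correcting them changes the glued connection by a form of small norm.

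Thus, after a gauge transformation, $\norm{\bA-\bA_0(z)}_1$ is small. By Lemma \ref{L:slice} we may also assume that $a=\bA-\bA_0(z)$ is coclosed. The pinning conditions are gauge invariant, so $(a,0)$ solves \eqref{E:thick}. If $R$ and then $m$ are large enough it satisfies \eqref{E:ball}, and uniqueness completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:degree}]
Let $\wt M\subset\cU_1\times\cH^+$ be the set of solutions of $F^+=\wt\omega\,\Phi/m$. Near each $(\bA(z),x,\wt\omega(z))$ it is cut out transversally, and it projects to $\T$ by a local diffeomorphism. The orientation it inherits from the determinant line agrees with that of $\T$ up to a sign, and this sign is independent of $z$. By local uniqueness, the map $z\mapsto(\bA(z),x,\wt\omega(z))$ is a local homeomorphism from the interior of $\cD$ to $\wt M$, commuting with the projections to $\T$.

This map is injective for large $m$. Indeed, away from the circles, $\bA(z)$ determines the topological type of $L$, and determines the holonomy of $\bB$ around any fixed loop up to $O(m^{-\delta})$. Configurations with the same $x$ and the same topological type differ by one of the $n_0$ characters in the proof of Lemma \ref{L:dirac}, and these are distinguished by their holonomy.

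By Proposition \ref{P:converse}, the image contains every point of $\wt M$ with $\wt\omega=0$. Computing the degree of $F^+$ with the perturbation $\wt\omega_0\Phi/m$, for a small regular value $\wt\omega_0$, we find that $\deg(w,1)$ is the degree of $\wt\omega:\cD\to\cH^+$ at zero, up to sign. Since $\wt\omega-\omega\to0$ uniformly, this is $\pm\deg\omega$, which is nonzero by Lemma \ref{L:dirac}.
\end{proof}

\section{Results}\label{S:results}
From now on $X$ is a connected oriented Riemannian three-manifold with $b=b(X)$ finite. We first show how to replace its ends by a manifold of the kind considered above.

\begin{lem}\label{L:closing}
Let $e$ be an end of $X$ and let $K\subset X$ be compact. There is a Riemannian manifold $\Omega\subset Y$ as in section \ref{S:instantons}, with $b_1(Y)=b$, such that a neighbourhood of $K$ embeds in $\Omega_1$, preserving the metric and orientation, and the following holds. For every Lipschitz function $u$ on $\Omega$ with $u|_\Sigma=0$, there is a locally Lipschitz function $\wt u$ on $X$ which equals $u$ on $K$, vanishes near $e$, and satisfies
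\[
	\int_X\abs{\nabla\wt u}^2\leq2\int_\Omega\abs{\nabla u}^2 .
\]
\end{lem}
\begin{proof}
Choose a compact connected domain $K'$ with $K$ in its interior, so large that its intersection pairing has rank $b$. By adding neighbourhoods of arcs, we arrange that each component of $X\setminus K'$ has connected frontier.

The kernel of $H_1(\pa K';\Q)\to H_1(K';\Q)$ is isotropic. So each boundary component of positive genus contains a non-separating simple curve which is nonzero in $H_1(K';\Q)$. Attaching a two-handle along it leaves $H_2$ unchanged, and kills a class which pairs trivially with $H_2$. So the rank of the pairing is unchanged. The same is true of filling a boundary sphere with a ball. Repeating this, we cap each boundary component with a handlebody, and obtain a closed manifold $Y$ with $b_1(Y)=b$. Remove the solid torus from the cap which replaces the component of $X\setminus K'$ containing $e$.

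Extend the metric of $K'$ to a metric $g'$ on $\Omega$ which is a product near $\Sigma$. Let $V_j$ be the union of the $j$th cap with the adjacent collar of $\pa K'$ in $K'$, chosen disjoint from $K$. Put $g=\kappa^2g'$, where $\kappa\geq1$ equals $1$ near $K$ and equals a large constant $\kappa_0$ on the $V_j$. By the Poincar\'e inequality there are constants $c_j$, with $c_j=0$ for the cap containing $\Sigma$, such that
\[
	\norm{u-c_j}^2_{H^1(V_j,g')}\leq C\kappa_0^{-1}\int_\Omega\abs{\nabla u}_g^2 .
\]
Let $\wt u$ equal $u$ on $K'$ outside the collars, equal $c_j$ on the corresponding component of $X\setminus K'$, and interpolate by a fixed cutoff function across the collars. Its Dirichlet integral is at most $(1+C\kappa_0^{-1})\int_\Omega\abs{\nabla u}_g^2$.
\end{proof}

\begin{thm}\label{T:main}
Suppose that $X$ has a non-parabolic end, and let $k\geq\max(b,1)$. Let $\gamma_1,\ldots,\gamma_b$ be disjoint embedded loops whose intersection numbers define linearly independent functionals on $H_2(X;\Q)$, and let $p_{b+1},\ldots,p_k$ be further distinct points. Then there is $m_0$ such that, for every $m\geq m_0$, $X$ carries an irreducible monopole with
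\[
	\sup\abs\Phi=m,\qquad2\pi(k-1)m<\cE\leq2\pi km ,
\]
whose Higgs field vanishes at each $p_i$ and at a point of each $\gamma_i$.
\end{thm}
\begin{proof}
Let $e$ be the non-parabolic end. Choose the spokes, the graph $\Gamma$ and the domain $K_0$ in $X$, with $K_0$ also containing two-cycles dual to the $\gamma_i$. Let $K_0\subset K_1\subset\cdots$ be an exhaustion of $X$, and let $\Omega^j\subset Y^j$ be given by Lemma \ref{L:closing} for $K_j$. The loops $\gamma_i$ form a basis of $H_1(Y^j;\Q)$. By Lemma \ref{L:closing} and \eqref{E:nonpar}, the inequality \eqref{E:poincare} holds on every $\Omega^j$ with one constant $C_0$. So the constant $m_0$ of Proposition \ref{P:concentration} does not depend on $j$.

Fix $m\geq m_0$. For each $j$, Proposition \ref{P:degree} gives an integer $w\geq m$ with $\deg(w,1)\neq0$. By Corollary \ref{C:invariance}, $\deg(w,w/m)\neq0$, so there is a pinned instanton of mass $m$. Its restriction to $K_j$ is a monopole $(A_j,\Phi_j)$ for the metric of $X$, with $\abs{\Phi_j}\leq m$ and energy at most $2\pi km$.

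By (M1), a subsequence converges modulo gauge to a monopole $(A,\Phi)$ on $X$ with the same bounds. The zeros persist, and so do the two lower bounds in Proposition \ref{P:concentration}. The first gives $\cE>2\pi(k-1)m$. The second shows that the curvature at a zero spans $\mathfrak{su}(2)$, so $A$ is irreducible.

It remains to show that no mass is lost. Suppose that $\sup\abs\Phi<m-2c$ with $c>0$. Put $u_j=m-\abs{\Phi_j}$ on $\Omega^j$, and $\chi_j=\min(\abs{\wt u_j}/c,1)$ on $X$. These functions vanish near $e$, and their Dirichlet integrals are bounded, by \eqref{E:bounds} and Lemma \ref{L:closing}. On any compact set they eventually equal $1$, so $\nabla\chi_j\to0$ weakly in $L^2$. By Mazur's lemma, there are finite convex combinations of them which equal $1$ on $K_0$ and have arbitrarily small Dirichlet integral. This contradicts the non-parabolicity of $e$.
\end{proof}

\begin{thm}\label{T:allmass}
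Suppose that $X$ has a non-parabolic end and that $b(X)=0$. For every $m>0$ and every $p\in X$ there is a monopole on $X$ with
\[
	\sup\abs\Phi=m,\qquad\Phi(p)=0,\qquad0<\cE\leq2\pi m .
\]
\end{thm}
\begin{proof}
Repeat the previous proof with $k=1$ and $\gamma_1=\{p\}$. Corollary \ref{C:invariance} now applies for every $m$, and the argument that $\sup\abs\Phi=m$ did not use the size of $m$. Since $\abs\Phi$ is not constant, $\cE>0$.
\end{proof}

\subsection{Nonexistence}
The converse is elementary, and needs no topological hypothesis.

\begin{prop}\label{P:liouville}
On a parabolic manifold, every monopole of finite energy is flat.
\end{prop}
\begin{proof}
The function $h=(1+\abs\Phi^2)^{1/2}$ satisfies $\abs{\nabla h}\leq\abs{\nabla\Phi}$ and $\Delta h\geq h^{-3}\abs{\nabla\Phi}^2$. For compactly supported functions $\chi_n$ as in \eqref{E:cutoffs},
\[
	\int_X\chi_nh^{-3}\abs{\nabla\Phi}^2\leq\norm{\nabla\chi_n}_{L^2}\,\cE^{1/2}\to0 .\qedhere
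\]
\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
The manifold has finitely many ends and $b(X)$ is finite. By Lemma \ref{L:ends} and Theorem \ref{T:main}, (a) implies (c). Clearly (c) implies (b), and (b) implies (a) by Proposition \ref{P:liouville}. The last assertion is Theorem \ref{T:allmass}.
\end{proof}

With infinitely many ends, a Green's function can spread its flux over all of them. A monopole cannot do so when the ends are separated by small spheres, because its flux through each of these is nearly quantized.

\begin{prop}\label{P:tree}
There is a complete non-parabolic three-manifold of bounded geometry, with $b(X)=0$, on which every monopole of finite energy is flat.
\end{prop}
\begin{proof}
Give the complement of three balls in $S^3$ a metric which is a product with the round sphere near each boundary component. Glue copies of it along the trivalent tree to form $X$. The averages of a function over two adjacent pieces differ by at most a constant times the $L^2$ norm of its gradient over them. Since the tree is transient, \eqref{E:nonpar} holds for functions of compact support. So $X$ is non-parabolic. It is simply connected, so $b(X)=0$.

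Consider a monopole of finite energy. Let $X_n$ be the union of the pieces at distance at most $n$ from a fixed one, and let $\cE_n$ be the energy in $X_{n+1}\setminus X_n$. Comparing averages of $\abs\Phi$ along a chain of pieces gives $\norm\Phi_{L^2(S)}\leq C\sqrt n$ for every sphere $S$ in the collars just outside $X_n$. Choose one such sphere in each collar, so that
\[
	\sum_S\norm{\nabla\Phi}_{L^2(S)}^2\leq C\cE_n .
\]
For large $n$ the curvature is small in $L^2(S)$. Since $S$ is simply connected, there is a gauge on $S$ in which $A=d+a$ with $\norm a_{H^1}\leq C\norm{F_A}_{L^2(S)}$. Integrating by parts,
\[
	\Big|\int_S\pair{\Phi,F_A}\Big|\leq\norm{\nabla\Phi}_{L^2}\norm a_{L^2}+C\norm\Phi_{L^2}\norm a_{L^4}^2\leq C\sqrt n\,\norm{\nabla\Phi}_{L^2(S)}^2 .
\]
By Stokes' theorem the energy in $X_n$ is at most $C\sqrt n\,\cE_n$. As $\sum\cE_n$ converges, $\liminf\sqrt n\,\cE_n=0$. So the total energy is zero.
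\end{proof}

\subsection{Conic and hyperbolic manifolds}
We record two special cases.

\begin{cor}\label{C:conic}
Let $X$ be a connected oriented asymptotically conic three-manifold with one end. For every $k\geq\max(b_2(X),1)$ it carries irreducible monopoles of charge $k$ and of every sufficiently large mass. If $b_2(X)=0$, it carries monopoles of charge one and of every mass, with the Higgs field vanishing at any given point.
\end{cor}
\begin{proof}
A conic end of dimension three is non-parabolic. By \cite{fadel-asymptotics}, a monopole of finite energy on such a manifold has $\abs\Phi\to\sup\abs\Phi=m$ at infinity, and in our normalization its energy is $2\pi m$ times its integer charge. The energy bounds in Theorems \ref{T:main} and \ref{T:allmass} therefore determine the charge.
\end{proof}

\begin{cor}
A complete connected oriented hyperbolic three-manifold with finitely generated fundamental group carries an irreducible monopole of finite energy if and only if its limit set is not the whole sphere.
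\end{cor}
\begin{proof}
Such a manifold is the interior of a compact manifold \cite{agol,calegari-gabai}. It is then parabolic exactly when its limit set is the whole sphere \cite{canary}.
\end{proof}

We close with some remarks on what has not been proved.
\begin{itemize}
\item When $b(X)>0$ our argument needs large mass, in order to keep condition (P2) from failing. It says nothing about small masses in that case, or about manifolds with $b(X)=\infty$.
\item The monopoles of Theorem \ref{T:allmass} are irreducible for large $m$, but for small $m$ we have shown only that they are not flat. If one of them is reducible, then $\Phi$ is a non-constant bounded harmonic section of a flat real line bundle, with finite Dirichlet integral. So they are all irreducible whenever $X$ has no such sections.
\item The method gives existence, but neither uniqueness nor a manifold structure on the set of solutions. Without assumptions on the ends, the linearized operator on $X$ need not be Fredholm.
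\end{itemize}

\section{Relation to previous results}\label{S:previous}
The closest earlier existence theorem is that of Oliveira \cite{oliveira}. On an asymptotically conic manifold with $b_2=0$, he inserts BPS solutions into a Dirac monopole and obtains, for large mass, an open subset of the moduli space. This follows the constructions of Taubes \cite{jaffe-taubes} and Floer \cite{floer}. Those results give more local information about the moduli space than ours, but they require a model at infinity. Corollary \ref{C:conic} shows what is gained in the conic setting. Gluing has also been carried out by S.\ Habibi Esfahani \cite{esfahani} for singular monopoles on rational homology spheres, and by W.\ Wang and R.\ Kimura \cite{wang-kimura} on asymptotically cylindrical manifolds with $b_1=b_2=0$. The solutions of \cite{wang-kimura} have infinite energy, as Proposition \ref{P:liouville} requires.

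The map $P$ of Lemma \ref{L:dirac} is the obstruction to the existence of a Dirac monopole with given singularities. It appears in \cite{oliveira} for conic ends. In the cylindrical case, Wang and Kimura show that it vanishes somewhere once there are enough singularities. What we add is that its degree survives in the nonabelian problem, and survives arbitrary changes of the metric outside a compact set.

Several of our tools are borrowed. The passage to a closed four-manifold, and the Fredholm theory and compactness that come with it, are due to Atiyah \cite{atiyah} and Braam \cite{braam}. The orientation is Donaldson's \cite{donaldson-orient}. The weighted H\"older norms and the proof of Lemma \ref{L:limits} by rescaling follow the pattern of T.\ Walpuski's gluing of instantons along submanifolds \cite{walpuski}. Concentration of large mass monopoles was studied on conic manifolds by D.\ Fadel and Oliveira \cite{fadel-oliveira}, and their exponential convergence to abelian fields by Fadel \cite{fadel-limit}, building on estimates in \cite{jaffe-taubes}. Proposition \ref{P:concentration} and the first step of Proposition \ref{P:converse} are versions of these arguments. The point of the former is that it sees the rest of the manifold only through \eqref{E:poincare}. Fadel asks in \cite{fadel-limit} whether the gluing construction on a conic manifold accounts for all well separated monopoles of large mass. Proposition \ref{P:converse} is a statement of this kind on the compact model, but we have not transferred it to conic ends.

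Finally, there is a parallel in dimension four. Taubes proved that every closed oriented Riemannian four-manifold carries non-flat instantons \cite{taubes-indefinite}, and M.\ Tsukamoto found an infinite connected sum which carries none of finite energy \cite{tsukamoto}. Our main theorem and Proposition \ref{P:tree} play these two roles for monopoles. The new feature in dimension three is that existence is decided by potential theory.

\end{document}
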